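# Finite type invariants of string links are degrees of Gauss maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koytcheff expressed Milnor's triple linking number by evaluating a cohomology class on a Gauss map defined on $S^6$, and hence as a degree. We prove that an invariant of string links, with values in any abelian group, is the evaluation of a cohomology class on one explicit Gauss map defined on $S^{2n}$ if and only if it has finite type $\le n$. The class is unique. In particular, every integer-valued finite type invariant is exactly a degree. Combined with Kosanović's realization theorem, this proves the Budney–Conant–Scannell–Sinha conjecture that embedding calculus gives the universal additive finite type invariants of knots over $\mathbb Z$.

## 1. Introduction

### 1.1. Previous results

Koytcheff [K1] proved that the triple linking number of a string link is
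$$\mu_{123}(L)=\langle\Phi_L^*\alpha,[S^6]\rangle,$$
where $\Phi_L:S^6\to(S^2)^3/\mathcal D$ is a Gauss map and $\alpha$ is a fixed integral class. He deduced a degree formula and a Pontryagin–Thom description, and asked exactly which invariants can be produced by such a construction or a modification of it. The best results known to me are the following.

* **Integrals.** Configuration space integrals give all real finite type invariants of string links, up to lower-order invariants and with anomaly corrections [BT, KMV]. Poirier [Po] interpreted such integrals for links as degrees, with denominators. Koytcheff and Volić [KV] obtained Milnor's homotopy invariants up to products of lower-order ones.
* **Gluing.** Koytcheff [K2] extended his construction to all integral graph cocycles for links in $\mathbb R^d$ with $d>3$. It gives integer multiples of the Bott–Taubes classes and does not cover $d=3$.
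* **Gauss diagrams.** These give exact integer counts in a generic projection [GPV, KP], but do not by themselves supply a cohomology class on a configuration space.
* **The homological embedding tower.** For long knots and real coefficients, Volić [Vo] identified type $n$ invariants with degree zero classes on stage $2n$. Moriya [Mo] proved that, for long knots over any field, the Vassiliev and Sinha spectral sequences have abstractly isomorphic $E_\infty$-pages. He left compatibility with the cohomology of the knot space as a conjecture.
* **The embedding tower.** Budney, Conant, Scannell and Sinha [BCSS] conjectured that the map from long knots to $\pi_0T_j$ is a universal additive invariant of type $\le j-1$ over $\mathbb Z$. This map is additive of type $\le j-1$ [BCKS] and surjective [Kos]. Universality was known over $\mathbb Q$, over $\mathbb Z_p$ for $j\le p+2$, and over $\mathbb Z$ for $j\le7$ [Kos, BH].

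### 1.2. String links and the Gauss map

Fix $k\ge1$. Let $\Omega=(0,1)^3$ and $J=[0,1]$. Let $M\subset(0,1)$ be a union of $k$ disjoint closed intervals, with interior $\mathring M$. Fix a piecewise polynomial $C^1$ embedding $K:J\to\mathbb R^3$ such that $K^{-1}(\overline\Omega)=M$ and $K|_M$ is the trivial string link, made of $k$ vertical segments. Thus $K$ joins the strands end to end by fixed arcs outside the cube. Put
$$V=\{\phi\in C^1(J,\mathbb R^3):\phi=0\text{ off }\mathring M\},\qquad \mathcal F=\{f\in K+V: f(\mathring M)\subset\Omega\}.$$
The set $\mathcal F$ is convex. It is open in $K+V$ because $K$ is transverse to $\partial\Omega$. Let $\mathcal L\subset\mathcal F$ be the open set of embeddings. Then $\pi_0\mathcal L$ is the usual set of isotopy classes of $k$-component string links.

A *singular link* is an immersion in $\mathcal F$ whose only self-intersections are finitely many double points, each with linearly independent tangents. One with $j$ double points has resolutions $f_\epsilon\in\pi_0\mathcal L$, indexed by $\epsilon\in\{\pm1\}^j$. Let $\mathcal I_j\subset H_0(\mathcal L)$ be generated by the sums $\sum_\epsilon\epsilon_1\cdots\epsilon_j[f_\epsilon]$. An invariant has *type $\le n$* if its linear extension vanishes on $\mathcal I_{n+1}$. Coefficients are integers unless indicated.

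For $f\in\mathcal F$ define the continuous function
$$\delta f(s,s')=\frac{f(s')-f(s)}{s'-s}\quad(s\ne s'),\qquad \delta f(s,s)=f'(s).$$
Fix $m\ge1$ and let $\Delta=\{0\le t_1\le\dots\le t_m\le1\}$. Let
$$Y=\{(f,t)\in\mathcal F\times\Delta:\ \delta f(t_i,t_j)\ne0\text{ for all }i\le j\}.$$
This is open in $\mathcal F\times\Delta$. Define
$$\gamma:Y\to\Delta\times(S^2)^{m(m+1)/2},\qquad \gamma(f,t)=\left(t,\Big(\frac{\delta f(t_i,t_j)}{|\delta f(t_i,t_j)|}\Big)_{i\le j}\right).$$
Let $E=\gamma(Y)$. Write $\partial Y$ and $\partial E$ for the parts of $Y$ and $E$ lying over $\partial\Delta$.

The set $E$ has a description that involves only configurations. A pair $(t,u)$ lies in $E$ exactly when there are points $y_1,\dots,y_m\in\mathbb R^3$ and nonzero vectors $w_1,\dots,w_m$ such that:

1. $y_i\in\Omega$ if $t_i\in\mathring M$, and $(y_i,w_i)=(K(t_i),K'(t_i))$ otherwise;
2. if $t_i<t_j$, then $y_i\neq y_j$ and $u_{ij}$ is the direction of $y_j-y_i$;
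3. if $t_i=t_j$, then $(y_i,w_i)=(y_j,w_j)$ and $u_{ij}$ is the direction of $w_i$.

Indeed, any such data are the values and derivatives of some $f\in\mathcal F$. In particular, $(E,\partial E)$ is a semialgebraic pair. It is a variant of Sinha's spaces of aligned configurations [Si].

The **Gauss map** of $L\in\mathcal L$ is
$$\Phi_L:(\Delta,\partial\Delta)\to(E,\partial E),\qquad\Phi_L(t)=\gamma(L,t).$$
We identify $\Delta/\partial\Delta$ with $S^m$ and write $[S^m]$ for the fundamental class of $(\Delta,\partial\Delta)$.

### 1.3. New results

**Theorem A.** *Let $k,m\ge1$ and $n=\lfloor m/2\rfloor$. Then $H_i(E,\partial E)=0$ for $i<m$, and $L\mapsto\Phi_{L*}[S^m]$ induces an isomorphism*
$$H_0(\mathcal L)/\mathcal I_{n+1}\ \cong\ H_m(E,\partial E).$$
*Consequently, for any abelian group $A$, an invariant $v:\pi_0\mathcal L\to A$ has type $\le n$ if and only if there is a class $\alpha\in H^m(E,\partial E;A)$ with*
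$$v(L)=\langle\Phi_L^*\alpha,[S^m]\rangle\qquad\text{for all }L.$$
*The class $\alpha$ is unique.*

The formula has no denominators, anomaly terms or lower-order indeterminacy. Every Milnor invariant $\mu_{i_1\dots i_r;j}$, with repeated indices allowed, has type $\le r$ [BN, Lin], so it is obtained from $S^{2r}$. The triple linking number is obtained from $S^4$, and from no smaller value of $m$.

By a *closed oriented pseudomanifold* we mean finitely many oriented simplices of one dimension whose facets are glued in pairs, compatibly with orientations.

**Theorem B.** *Let $m=2n\ge2$. There are a compact pointed polyhedron $Q\subset\mathbb R^{N+1}$ and a map $\iota:(E,\partial E)\to(Q,*)$, depending only on $k$ and $n$, such that the maps $\Psi_L=\iota\Phi_L:S^{2n}\to Q$ have the following properties.*

**(a)** *An integer-valued invariant $v$ has type $\le n$ if and only if there are a closed oriented $(N-2n)$-dimensional pseudomanifold $W$ and a map $w:W\to\mathbb R^{N+1}\setminus Q$ such that, for all $L$,*
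$$v(L)=\deg\left(S^{2n}\times W\to S^N,\quad (t,y)\mapsto\frac{\Psi_L(t)-w(y)}{|\Psi_L(t)-w(y)|}\right).$$

**(b)** *There is an integer $c=c(k,n)\ge1$ such that each such $v$ satisfies $c\,v(L)=\deg(g\circ\Sigma^r\Psi_L)$ for some map $g:\Sigma^rQ\to S^{2n+r}$ independent of $L$.*

**(c)** *Let $\tau:\Sigma^{2n}\mathcal L_+\to Q$ be the Pontryagin–Thom collapse for $\mathcal L\times\Delta\subset\mathcal L\times\mathbb R^{2n}$, followed by $(L,t)\mapsto\Psi_L(t)$. For every $A$, the map $\tau^*:H^{2n}(Q;A)\to H^0(\mathcal L;A)$ is injective, and its image is the group of invariants of type $\le n$.*

Let $T_j$ be the $j$-th stage of the Goodwillie–Weiss tower for string links, recalled in §7. Let $\mathrm{ev}_j:\pi_0\mathcal L\to\pi_0T_j$ be the canonical map.

**Theorem C.** **(a)** *Every invariant of $k$-component string links of type $\le n$, with values in any abelian group, factors through $\mathrm{ev}_{2n}$.*

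**(b)** *For long knots and every $j\ge1$, the map $\mathrm{ev}_j$ induces an isomorphism*
$$\{\text{knots}\}/C_j\text{-equivalence}\ \cong\ \pi_0T_j.$$
*Hence $\mathrm{ev}_j$ is a universal additive invariant of type $\le j-1$ over $\mathbb Z$, as conjectured in [BCSS].*

Our target differs from that of [K1], and $\alpha$ is characterized uniquely rather than given by a closed formula. I do not prove that $c=1$ in Theorem B(b), or that every integral weight system comes from an integral invariant.

**Method.** We compute the homology of $(Y,\partial Y)$ in two ways. The map to $E$ has convex fibers and is a homology equivalence. The projection to $\mathcal F$ has fiber $\Delta$ over embeddings, and its fibers over singular links with between $1$ and $n$ double points contribute nothing. Links with $n+1$ double points impose the Vassiliev relations. A dimension count shows that nothing else contributes in the relevant degrees.

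The use of polynomial approximations and duality is Vassiliev's [Va]. Evaluating singular knots on configurations also underlies [Mo], and the dimension count is in the spirit of Weiss's estimates [W2].

### 1.4. Standard tools

We use the triangulation and dimension theory of semialgebraic sets [BCR], and the following facts about sheaf cohomology [Br, Iv].

**(S1)** On locally contractible metrizable spaces, sheaf cohomology with constant coefficients agrees naturally with singular cohomology.

**(S2)** For an oriented $r$-manifold $P$ with boundary, $H_j(P,\partial P)\cong H_c^{r-j}(P)$, naturally for open inclusions. For $P'$ open in a locally compact Hausdorff space $P$, there is a long exact sequence
$$\cdots\to H_c^{j-1}(P\setminus P')\to H_c^j(P')\to H_c^j(P)\to H_c^j(P\setminus P')\to\cdots.$$

**(S3)** Let $X\subset\mathbb R^p$ be locally closed, and let $Z\subset X\times\Delta$ be open, with fibers $Z_x$. Suppose that, for every $i$, the points $x$ with $H_c^i(Z_x)\ne0$ lie in a semialgebraic set of dimension $\le r-i$. Then $H_c^j(Z)=0$ for $j>r$. If $H_c^*(Z_x)=0$ for all $x$, then $H_c^*(Z)=0$.

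To see (S3), use the Leray spectral sequence $H_c^a(X;R^i\pi_!\mathbb Z)\Rightarrow H_c^{a+i}(Z)$. The stalk of $R^i\pi_!\mathbb Z$ at $x$ is $H_c^i(Z_x)$. Taking the closure of a semialgebraic set preserves its dimension, so this sheaf is supported on a closed set of dimension $\le r-i$.

## 2. Replacing $E$ by $Y$

Throughout §§2–5, $m\ge1$ and $n=\lfloor m/2\rfloor$.

**Lemma 1.** *The map $\gamma_*:H_*(Y,\partial Y)\to H_*(E,\partial E)$ is an isomorphism.*

*Proof.* Let $(t^0,u)=\gamma(f_0,t^0)$. Choose open spherical caps $C_{ij}$ of radius less than $\pi/2$ centered at the $u_{ij}$. Let $R$ be the intersection of $\Delta$ with an open ball about $t^0$. Take the ball so small that $\gamma(f_0,t)\in R\times\prod C_{ij}$ for all $t\in R$. The sets $E\cap(R\times\prod C_{ij})$ obtained in this way form a neighborhood basis at $(t^0,u)$.

The preimage of such a set is
$$\{(f,t)\in\mathcal F\times R:\ \delta f(t_i,t_j)\in\mathbb R_{>0}C_{ij}\text{ for all }i\le j\}.$$
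The cones $\mathbb R_{>0}C_{ij}$ and the set $\mathcal F$ are convex, and $\delta f$ is linear in $f$. Moving $f$ linearly to $f_0$ therefore deformation retracts this preimage onto $\{f_0\}\times R$, which is contractible.

The spaces $Y$ and $\partial Y$ are locally contractible, being open in $\mathcal F\times\Delta$ and $\mathcal F\times\partial\Delta$. So are $E$ and $\partial E$, being semialgebraic. By (S1), for every abelian group $A$, the map $A_E\to R\gamma_*A_Y$ is a quasi-isomorphism on stalks. Hence $\gamma^*:H^*(E;A)\to H^*(Y;A)$ is an isomorphism.

The same argument applies to $\partial Y\to\partial E$, because $R\cap\partial\Delta$ is star-shaped about $t^0$ when $t^0\in\partial\Delta$ and $R$ is small. The five lemma gives an isomorphism in relative cohomology. Taking $A=\mathbb Q/\mathbb Z$ gives the statement in integral homology. ∎

For $X\subset\mathcal F$ put
$$Y_X=Y\cap(X\times\Delta),\qquad h_q(X)=H_{m+q}(Y_X,Y_X\cap\partial Y).$$
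If $X\subset\mathcal L$, then $Y_X=X\times\Delta$, so $h_q(X)=H_q(X)$. Under Lemma 1, the map in Theorem A becomes the map
$$\theta:H_0(\mathcal L)=h_0(\mathcal L)\to h_0(\mathcal F)$$
induced by inclusion. We must show that $\theta$ is onto with kernel $\mathcal I_{n+1}$, and that $h_q(\mathcal F)=0$ for $q<0$.

## 3. The fibers of $Y\to\mathcal F$

A *defect* of $f\in\mathcal F$ is either a two-element set $\{s,s'\}$ with $f(s)=f(s')$, or a singleton $\{s\}$ with $f'(s)=0$. All defects lie in $\mathring M$, and $f$ is an embedding exactly when it has none.

A *chain of length $c$* is a sequence of defects $e_1,\dots,e_c$ such that
$$e_a\not\subset e_1\cup\dots\cup e_{a-1}\qquad\text{for every }a.$$
Let $c(f)$ be the supremum of the lengths of chains. If $c(f)$ is finite, the union of a longest chain contains every defect, so there are only finitely many defects.

For a finite set $X\subset J$, put
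$$B_X=\{t\in\Delta:X\subset\{t_1,\dots,t_m\}\}.$$
These are compact polyhedra, and $B_X\cap B_{X'}=B_{X\cup X'}$. If $|X|>m$, then $B_X$ is empty. If $|X|\le m$, then $B_X$ is contractible: regarding points of $\Delta$ as multisets, adjoining $X$ is a homeomorphism $\Delta^{m-|X|}\to B_X$.

The fiber of $Y$ over $f$ is
$$Y_f=\Delta\setminus B(f),\qquad B(f)=\bigcup_{e\text{ a defect of }f}B_e.$$
When $f$ has finitely many defects,
$$H_c^i(Y_f)=H^i(\Delta,B(f))=\widetilde H^{i-1}(B(f)),$$
with the convention $\widetilde H^{-1}(\emptyset)=\mathbb Z$.

**Lemma 2.** *Suppose $1\le c=c(f)<\infty$.*

1. *If $H_c^i(Y_f)\ne0$, then $i\le c-1$.*
2. *Suppose $f$ is a singular link, so that it has $c$ double points. Then $H_c^i(Y_f)=0$ for $i\ne n$. If $c\le n$, then $H_c^*(Y_f)=0$.*

*Proof.* By the nerve theorem, $B(f)$ is homotopy equivalent to the simplicial complex $\mathcal N$ whose simplices are the nonempty sets of defects with union of size at most $m$.

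(1) If the union of all defects has size at most $m$, then $\mathcal N$ is a simplex and there is nothing to prove. Suppose it has size greater than $m$.

Let $P$ be the poset of nonempty unions of defects that have size at most $m$. Sending a simplex to its union, and an element of $P$ to the set of defects it contains, gives a Galois connection between the face poset of $\mathcal N$ and $P$. Hence $\mathcal N\simeq|P|$.

Let $X_1\subsetneq\dots\subsetneq X_r$ lie in $P$. Put $X_0=\emptyset$, and let $X_{r+1}$ be the union of all defects, which strictly contains $X_r$. For $1\le a\le r+1$, choose a defect contained in $X_a$ but not in $X_{a-1}$. These defects form a chain, so $r+1\le c$. Thus $\dim|P|\le c-2$, which proves (1).

(2) Here the defects are $c$ disjoint pairs, so $\mathcal N$ is the $(n-1)$-skeleton of a $(c-1)$-simplex. Its reduced cohomology is concentrated in degree $n-1$, and it vanishes when $c\le n$. ∎

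## 4. Singular links and the Vassiliev relations

We first record the standard local picture. Let $f$ be a singular link with defects $e_a=\{s_a,s_a'\}$, $1\le a\le j$. Let $\nu_a$ be a unit vector normal to $f'(s_a)$ and $f'(s'_a)$.

By the implicit function theorem, for $g\in\mathcal F$ near $f$ there is a unique pair $e_a(g)=\{s_a(g),s_a'(g)\}$ near $e_a$ such that
$$g(s_a'(g))-g(s_a(g))=x_a(g)\,\nu_a$$
for some real number $x_a(g)$. The pair and the number are $C^1$ functions of $g$. At $f$,
$$dx_a(\phi)=\nu_a\cdot(\phi(s_a')-\phi(s_a)).\tag{1}$$
Since $\delta g$ is uniformly close to $\delta f$, every defect of $g$ is close to a defect of $f$. Therefore:

> **(L)** Every $g$ near $f$ is a singular link, and its defects are exactly the $e_a(g)$ with $x_a(g)=0$.

The resolution $f_\epsilon$ is the isotopy class of the nearby $g$ with $\operatorname{sign}x_a(g)=\epsilon_a$ for all $a$. Changing the choices of $\nu_a$ affects only the overall sign of the alternating sum of resolutions.

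**Lemma 3.** $\theta(\mathcal I_{n+1})=0$.

*Proof.* Let $f$ have $n+1$ double points. Let $\phi_a\in V$ be $\nu_a$ times a small bump function, positive at $s'_a$ and supported near it. For $z\in[-1,1]^{n+1}$ put $f^z=f+\sum_a z_a\phi_a$. By (L), the defects of $f^z$ are exactly the $e_a$ with $z_a=0$, and $f^\epsilon$ represents $f_\epsilon$.

The compact sets $B_{e_1},\dots,B_{e_{n+1}}$ have empty common intersection, since $2n+2>m$. Choose continuous functions $\rho_a:\Delta\to[0,1]$, equal to $1$ on $B_{e_a}$, whose supports have empty common intersection. Triangulate $\Delta$ so finely that on each simplex some $\rho_a$ vanishes identically.

The class $\theta[f_\epsilon]$ is represented by the section $t\mapsto(f^\epsilon,t)$ of $Y\to\Delta$. This section is linearly homotopic to
$$\sigma_\epsilon(t)=\Big(f+\sum_a\epsilon_a\rho_a(t)\phi_a,\ t\Big).$$
The homotopy stays in $Y$, because for $t\in B_{e_a}$ the coefficient of $\phi_a$ remains $\epsilon_a$ throughout. It is a homotopy through sections, so it keeps $\partial\Delta$ in $\partial Y$.

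On a simplex where $\rho_a=0$, the map $\sigma_\epsilon$ does not depend on $\epsilon_a$. Hence $\sum_\epsilon\epsilon_1\cdots\epsilon_{n+1}\,\sigma_{\epsilon*}$ sends every simplex of the triangulation to the zero singular chain. ∎

## 5. Proof of Theorem A

### 5.1. Polynomial approximation

Let $V_d\subset V$ consist of the maps that are polynomial of degree $\le d$ on each component of $M$. Put $F_d=\mathcal F\cap(K+V_d)$. The union of the $V_d$ is dense in $V$, and
$$h_*(\mathcal F)=\varinjlim_d h_*(F_d),\qquad H_0(\mathcal L)=\varinjlim_d H_0(\mathcal L\cap F_d).\tag{2}$$

Indeed, take a map from a compact polyhedron to $Y$. Keep its $\Delta$-coordinate. Approximate its $\mathcal F$-coordinate by a map that is affine on the simplices of a fine triangulation and sends the vertices into some $K+V_d$. Since $Y$ is open, the linear homotopy to a close approximation stays in $Y$, and it preserves $\partial Y$. A subpolyhedron already mapped into $Y_{F_{d_0}}$ stays there if its vertices are left unchanged. Applying this to cycles and to homologies proves the first equality. The second is proved in the same way.

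Now fix $d\ge4m+11$, and write $F=F_d$ and $p=\dim F$. The set $F$ is open and semialgebraic in $K+V_d$. By Hermite interpolation, the values and first derivatives of an element of $K+V_d$ at any $2m+4$ distinct points of $\mathring M$ can be prescribed arbitrarily.

For $U\subset F$ open, $Y_U$ is an oriented manifold of dimension $p+m$ with boundary $Y_U\cap\partial Y$. By (S2),
$$h_q(U)\cong H_c^{p-q}(Y_U),\tag{3}$$
naturally in $U$.

Let $G_j\subset F$ be the set of singular links with at most $j$ double points, including embeddings. It is open by (L).

### 5.2. Discarding the complicated singularities

Call a chain *generic* if it consists of pairwise disjoint pairs $\{s,s'\}$, each with $f'(s)$ and $f'(s')$ linearly independent. Let $Z_c\subset F$ be the set of maps having a chain of length $c$. Let $Z_c'$ be the set of maps having a nongeneric chain of length $c$. Both sets are semialgebraic.

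**Lemma 4.** *For $1\le c\le m+2$, we have $\dim Z_c\le p-c$ and $\dim Z_c'\le p-c-1$.*

*Proof.* The union of a chain consists of $\ell\le2c$ points, with equality only if the chain consists of disjoint pairs. Fix $\ell$ and one of the finitely many patterns describing the defects as subsets of these $\ell$ ordered points.

For fixed positions of the points, each defect imposes a vector equation $f(s)=f(s')$ or $f'(s)=0$. By the definition of a chain, each equation involves a value or derivative that appears in no earlier equation. By interpolation, the resulting $3c$ affine equations on $K+V_d$ are independent.

Letting the points vary, we obtain a semialgebraic set of maps of dimension at most $p-3c+\ell$. This is at most $p-c$, and at most $p-c-1$ unless the chain consists of disjoint pairs.

For disjoint pairs, the equations leave all the derivatives at the chosen points free. Linear dependence of the two tangents at one pair is then a further nontrivial algebraic condition, which lowers the bound by at least one. ∎

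**Lemma 5.** *The map $h_q(G_{n+1})\to h_q(F)$ is an isomorphism for $q\le0$.*

*Proof.* Put $\Theta=F\setminus G_{n+1}$. Suppose $f\in\Theta$ and $H_c^i(Y_f)\ne0$. Then $0\le i\le m$. We claim that
$$f\in Z_{i+2}\cup Z'_{i+1}.\tag{4}$$

Assume $f\notin Z_{i+2}$, so that $c(f)\le i+1$. Since $f$ is not an embedding, Lemma 2(1) gives $c(f)=i+1$. Choose a chain $e_1,\dots,e_{i+1}$. If it is nongeneric, (4) holds.

Suppose it is generic. If $e$ were any other defect, then $e,e_1,\dots,e_{i+1}$ would be a longer chain, because the $e_a$ are disjoint pairs and none is contained in $e$. So there are no other defects, and $f$ is a singular link with $i+1$ double points. Lemma 2(2) now forces $i=n$. Thus $f\in G_{n+1}$, a contradiction. This proves (4).

By Lemma 4, the set in (4) has dimension at most $p-2-i$. By (S3), $H_c^j(Y_\Theta)=0$ for $j\ge p-1$. The exact sequence in (S2) shows that $H_c^j(Y_{G_{n+1}})\to H_c^j(Y_F)$ is an isomorphism for $j\ge p$. Apply (3). ∎

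### 5.3. The remaining strata

**Lemma 6.** *We have $h_q(G_{n+1})=0$ for $q<0$. The map $H_0(\mathcal L\cap F)\to h_0(G_{n+1})$ is onto, and its kernel maps into $\mathcal I_{n+1}\subset H_0(\mathcal L)$.*

*Proof.* Let $S=G_{n+1}\setminus G_n$. At $f\in S$, the differentials (1) are independent on $V_d$, by interpolation. So $x_1,\dots,x_{n+1}$ are the first coordinates of a chart $U\cong(-\eta,\eta)^p$ about $f$ on which (L) holds. Call such a chart a *box*. In a box, $S$ is given by $x_1=\dots=x_{n+1}=0$. Thus $S$ is a semialgebraic submanifold of dimension $p-n-1$.

*Step 1: an exact sequence.* Let $U\subset G_{n+1}$ be any open set. By Lemma 2(2), the fibers over $G_n\setminus\mathcal L$ have zero compactly supported cohomology. By (S2), (S3) and (3),
$$H_q(U\cap\mathcal L)\cong h_q(U\cap G_n)\qquad\text{for all }q.$$
The fibers over $S$ have compactly supported cohomology only in degree $n$. Since $\dim S+n=p-1$, (S3) gives
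$$H_c^j(Y_{U\cap S})=0\qquad\text{for }j\ge p.\tag{5}$$
Apply the exact sequence in (S2) to $Y_{U\cap G_n}\subset Y_U$. It shows that $h_q(U)=0$ for $q<0$, and it gives an exact sequence
$$H_c^{p-1}(Y_{U\cap S})\to H_0(U\cap\mathcal L)\to h_0(U)\to0,\tag{6}$$
natural for inclusions of open sets. Taking $U=G_{n+1}$ proves the vanishing and surjectivity statements.

*Step 2: the kernel is generated locally.* For open $U,U'\subset G_{n+1}$, Mayer–Vietoris and (5) show that
$$H_c^{p-1}(Y_{U\cap S})\oplus H_c^{p-1}(Y_{U'\cap S})\to H_c^{p-1}(Y_{(U\cup U')\cap S})$$
is onto. Compactly supported cohomology commutes with directed unions of open sets. Hence $H_c^{p-1}(Y_S)$ is generated by the images of the groups $H_c^{p-1}(Y_{U\cap S})$, where $U$ ranges over boxes.

By naturality of (6), the kernel of $H_0(\mathcal L\cap F)\to h_0(G_{n+1})$ is generated by the images of the kernels of $H_0(U\cap\mathcal L)\to h_0(U)$, for boxes $U$.

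*Step 3: the kernel in a box.* Let $U$ be a box about $f$. The components of $U\cap\mathcal L$ are the $2^{n+1}$ orthants $U_\epsilon$, which represent the resolutions of $f$. Suppose $\xi=\sum_\epsilon\lambda_\epsilon[U_\epsilon]$ maps to zero in $h_0(U)$.

Fix an index $a$, and enlarge $Y_U$ by ignoring the $a$-th double point:
$$Y^a=\{(g,t)\in U\times\Delta:\ \text{for each }b\ne a,\ x_b(g)\ne0\text{ or }t\notin B_{e_b(g)}\}.$$
This set is open and contains $Y_U$. Put $U^a=\{g\in U:x_b(g)\ne0\text{ for all }b\ne a\}$.

Over $U^a$, the fiber of $Y^a$ is all of $\Delta$. Over any other point of $U$, it is the complement of the union of the sets $B_e$ for between $1$ and $n$ disjoint pairs $e$. As in Lemma 2(2), such a fiber has zero compactly supported cohomology. By (S2) and (S3), inclusion induces an isomorphism
$$H_0(U^a)=H_m(U^a\times\Delta,U^a\times\partial\Delta)\cong H_m(Y^a,\partial Y^a).$$

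The class $\xi$ vanishes in $H_m(Y^a,\partial Y^a)$, because it vanishes in $h_0(U)$. It therefore vanishes in $H_0(U^a)$. This says that $\lambda_\epsilon+\lambda_{\epsilon'}=0$ whenever $\epsilon$ and $\epsilon'$ differ only in position $a$.

Since $a$ was arbitrary, $\xi$ is an integer multiple of $\sum_\epsilon\epsilon_1\cdots\epsilon_{n+1}[U_\epsilon]$. Its image lies in $\mathcal I_{n+1}$. ∎

### 5.4. Conclusion

By Lemma 5, the conclusions of Lemma 6 hold with $F_d$ in place of $G_{n+1}$, for all large $d$. Pass to the direct limit using (2). We obtain $h_q(\mathcal F)=0$ for $q<0$, the surjectivity of $\theta$, and $\ker\theta\subset\mathcal I_{n+1}$. Lemma 3 gives the reverse inclusion. Lemma 1 now yields the homological statements of Theorem A.

Since $H_{m-1}(E,\partial E)=0$, the universal coefficient theorem gives
$$H^m(E,\partial E;A)\cong\operatorname{Hom}\big(H_0(\mathcal L)/\mathcal I_{n+1},A\big).$$
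This isomorphism sends $\alpha$ to the invariant $L\mapsto\langle\Phi_L^*\alpha,[S^m]\rangle$. Theorem A follows. ∎

## 6. Proof of Theorem B

The pair $(E,\partial E)$ is semialgebraic and $\partial E$ is closed in $E$. By semialgebraic triangulation, it is homotopy equivalent as a pair to a finite simplicial pair $(E_0,E_1)$.

Let $Q$ be $E_0$ with a cone attached along $E_1$, based at the cone point. The cone is a contractible subcomplex, so the identity of $Q$ is homotopic to a map sending the whole cone to the basepoint. Composing gives a map $\iota:(E,\partial E)\to(Q,*)$ that induces isomorphisms in homology and cohomology. By Theorem A, the $A$-valued invariants of type $\le n$ are exactly the functions
$$L\mapsto\langle\beta,\Psi_{L*}[S^{2n}]\rangle,\qquad\beta\in H^{2n}(Q;A),\tag{7}$$
and $\beta$ is unique. Embed $Q$ as a polyhedron in $\mathbb R^{N+1}$, with $N>2n$.

(a) Alexander duality gives an isomorphism
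$$H_{N-2n}(\mathbb R^{N+1}\setminus Q)\cong H^{2n}(Q).$$
The class corresponding to a cycle evaluates on cycles of $Q$ by the linking number. Every integral homology class is represented by a map $w$ from a closed oriented pseudomanifold $W$: glue the simplices of a singular cycle along cancelling facets. The linking number of $\Psi_L$ and $w$ is the degree of the displayed map, up to a sign that depends only on the dimensions and can be absorbed in the orientation of $W$. These degrees are therefore exactly the functions (7) with $A=\mathbb Z$.

(b) The complex $Q$ is finite, and the stable homotopy groups of spheres are finite in positive degrees. Hence the map from the stable cohomotopy group $\widetilde\pi_s^{2n}(Q)$ to $H^{2n}(Q)$ has finite cokernel. Let $c$ be its order. Then $c\beta$ is represented by a map $g:\Sigma^rQ\to S^{2n+r}$, and (7) gives the formula.

(c) The collapse $S^{2n}\to\Delta/\partial\Delta$ has degree one. So $\tau^*\beta$ corresponds under the suspension isomorphism to the function (7). ∎

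## 7. Proof of Theorem C

Let $\mathcal O_m$ be the poset of open subsets of $M$ that are disjoint unions of a collar of $\partial M$ and at most $m$ open intervals. For $U\in\mathcal O_m$, let $\operatorname{Emb}(U)$ be the space of smooth embeddings $U\to\overline\Omega$ that agree with $K$ near $\partial M$ and send $U\setminus\partial M$ into $\Omega$. By definition [W1],
$$T_m=\operatorname*{holim}_{U\in\mathcal O_m^{\mathrm{op}}}\operatorname{Emb}(U),$$
and $\mathrm{ev}_m$ is induced by restriction of smooth string links.

### 7.1. Part (a)

The case $n=0$ is trivial, so let $m=2n\ge2$. For $U\in\mathcal O_m$, let
$$\Delta_U=\{t\in\Delta:\ t_i\in U\cup(J\setminus M)\text{ for all }i\}.$$
This is open in $\Delta$. Extend $g\in\operatorname{Emb}(U)$ by $K$ over $J\setminus M$. By the description of $E$ in §1.2, the formula for $\gamma$ defines a map
$$\Phi_g:(\Delta_U,\Delta_U\cap\partial\Delta)\to(E,\partial E).$$
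It depends continuously on $g$ and is compatible with restriction. Put
$$\widehat\Delta=\operatorname*{hocolim}_{U\in\mathcal O_m}\Delta_U,\qquad\partial\widehat\Delta=\operatorname*{hocolim}_{U\in\mathcal O_m}(\Delta_U\cap\partial\Delta).$$
Mapping out of a homotopy colimit gives the homotopy limit of the mapping spaces. We therefore obtain a continuous map
$$T_m\to\operatorname{Map}\big((\widehat\Delta,\partial\widehat\Delta),(E,\partial E)\big).\tag{8}$$
It sends the point determined by a string link $L$ to $\Phi_L\circ\pi$, where $\pi:\widehat\Delta\to\Delta$ is the projection.

We use the following theorem [Lu, Theorem A.3.1]. Suppose a diagram of open subsets of a space $X$ is indexed by a poset, and that for each $x\in X$ the indices whose sets contain $x$ form a subposet with contractible nerve. Then the homotopy colimit of the diagram maps to $X$ by a weak equivalence.

For $t\in\Delta$, the relevant subposet consists of the $U\in\mathcal O_m$ containing $\{t_1,\dots,t_m\}\cap M$. It is nonempty and directed downward, because one can take an arbitrarily short collar together with arbitrarily short intervals about the interior points. So its nerve is contractible. Hence both $\widehat\Delta\to\Delta$ and $\partial\widehat\Delta\to\partial\Delta$ are weak equivalences.

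Evaluating (8) on $\pi_*^{-1}[S^m]$ now defines a function
$$\pi_0T_m\to H_m(E,\partial E)\cong H_0(\mathcal L)/\mathcal I_{n+1},$$
where the isomorphism is Theorem A. This function sends $\mathrm{ev}_m(L)$ to the class of $L$. Every invariant of type $\le n$ therefore factors through $\mathrm{ev}_{2n}$. ∎

### 7.2. Part (b)

Let $k=1$, and write $\sim_j$ for $C_j$-equivalence. The relation $\sim_{j+1}$ implies $\sim_j$. We use three published theorems. The second and third are proved in standard models of the tower, which are equivalent to the one above compatibly with the evaluation maps [Si, Kos].

1. **Gusarov–Habiro** [Gu, Ha]. We have $L\sim_jL'$ if and only if $[L]-[L']\in\mathcal I_j$. Knots modulo $\sim_j$ form an abelian group under connected sum, and the quotient map is a universal additive invariant of type $\le j-1$.

2. **Budney–Conant–Koytcheff–Sinha** [BCKS]. The set $\pi_0T_j$ is an abelian group, and $\mathrm{ev}_j$ is a monoid homomorphism that is constant on $\sim_j$-classes.

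3. **Kosanović** [Kos]. Each $\mathrm{ev}_r$ is surjective. More precisely, if $L$ is a knot and $x\in\pi_0T_{r+1}$ lies over $\mathrm{ev}_r(L)$, then there is a knot $L'\sim_rL$ with $\mathrm{ev}_{r+1}(L')=x$.

The last statement is the main theorem of [Kos], applied with base knot $L$, which is arbitrary there. That theorem realizes every component of the fiber of $T_{r+1}\to T_r$ over $L$ by a collection of capped gropes of degree $r$ on $L$. The resulting knot is $C_r$-equivalent to $L$ by [CT].

By statements 2 and 3, $\mathrm{ev}_j$ induces a surjective homomorphism from knots modulo $\sim_j$ to $\pi_0T_j$. It remains to prove injectivity.

Suppose $\mathrm{ev}_j(L)=\mathrm{ev}_j(L')$. We construct knots $L_r$, for $r\ge j$, such that
$$L_r\sim_jL,\qquad\mathrm{ev}_r(L_r)=\mathrm{ev}_r(L').$$
Take $L_j=L$. Given $L_r$, the element $\mathrm{ev}_{r+1}(L')$ lies over $\mathrm{ev}_r(L_r)$. Statement 3 gives $L_{r+1}\sim_rL_r$ with $\mathrm{ev}_{r+1}(L_{r+1})=\mathrm{ev}_{r+1}(L')$. Since $r\ge j$, we have $L_{r+1}\sim_jL$.

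Now take $r=2j$. Apply part (a) to the invariant $\pi_0\mathcal L\to H_0(\mathcal L)/\mathcal I_{j+1}$, which has type $\le j$. It gives
$$[L_{2j}]-[L']\in\mathcal I_{j+1}\subset\mathcal I_j.$$
By statement 1, $L_{2j}\sim_jL'$, and hence $L\sim_jL'$. This proves injectivity. Universality follows from statement 1. ∎
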